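\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{concl}[theorem]{Conclusion}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{factA}{Fact A}
\newtheorem*{factB}{Fact B}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{conv}[theorem]{Convention}
\newtheorem{expl}[theorem]{Example}
\newtheorem{disc}[theorem]{Discussion}

\newcommand{\ind}{\mathrel{\raise0.2ex\hbox{\ooalign{\hidewidth$\vert$\hidewidth\cr\raise-0.9ex\hbox{$\smile$}}}}}
\newcommand{\SP}{\mathrm{SP}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Sep}{\mathrm{Sep}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\trg}{T_{\mathrm{rg}}}

\title{Shelah's order $\le_{\SP}$ is linear}
\author{Claude}
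\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, in ZFC, for each countable theory, each $\lambda=\lambda^{\aleph_0}$ and each regular $\theta\le\lambda$, when every model of size $\lambda$ has a $\theta$-saturated elementary extension of the same size. We show that for a simple unstable theory the answer depends only on the least dimension in which amalgamation of independent systems of models fails. We conclude that the associated order $\le_{\SP}$ is linear and has countably many classes.
\end{abstract}

\maketitle

Simple theories were introduced by Shelah \cite{Sh93} in connection with the following problem. For a complete countable theory $T$, let $\SP_T(\lambda,\theta)$ say that every model of $T$ of size $\lambda$ has a $\theta$-saturated elementary extension of size $\lambda$. For which $\lambda$ and $\theta$ does this hold, and how does the answer depend on $T$?

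Following Shelah and Ulrich \cite{ShU}, call $(\theta,\lambda)$ \emph{nice} if $\theta$ is regular and $\theta\le\lambda=\lambda^{\aleph_0}$. Write $T_0\le_{\SP}T_1$ if $\SP_{T_1}(\lambda,\theta)$ implies $\SP_{T_0}(\lambda,\theta)$ for all nice pairs. The two ends of this order have long been understood.

\begin{factA}[Shelah \cite{Sh93,Shc}; see also \cite{ShU}]
Let $(\theta,\lambda)$ be nice. If $T$ is stable, or if $\lambda^{<\theta}=\lambda$, then $\SP_T(\lambda,\theta)$ holds. If $T$ is not simple and $\lambda^{<\theta}>\lambda$, it fails. For some nice pair it fails for every unstable $T$.
\end{factA}

The problem is therefore about the simple unstable theories. The random graph $\trg$ is least among them, and under GCH they are all maximal. Without GCH more can happen. Let $T_{k+1,k}$ be the theory of the generic $k$-uniform hypergraph with no complete subhypergraph on $k+1$ vertices. It is simple exactly when $k\ge3$ (Hrushovski \cite{Hr}).

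\begin{factB}[Shelah and Ulrich \cite{ShU}]
It is consistent that $T_{k+1,k}\not\le_{\SP}T_{k'+1,k'}$ whenever $2\le k<k'$.
\end{factB}

Shelah and Ulrich also prove that, under the singular cardinals hypothesis, theories with type amalgamation in all dimensions lie below $\trg$. These results agree with Shelah's suggestion that the simple theories should fall into $\omega+1$ families according to amalgamation (see \cite{Sh702,Ko}). They leave open whether there are further classes, whether the order is linear, and whether there is a greatest simple theory. There was reason for doubt: the same hypergraphs give a chain in Keisler's order \cite{MS1}, and that order turned out to have continuum many incomparable simple classes \cite{MS2}.

In this paper we show that there are no further classes. To a simple theory we attach a \emph{degree} $d(T)\in\{3,4,\dots,\infty\}$, the least $k$ for which $(k+1)$-amalgamation of countable models fails (\ref{d:degree}). For each $k$ we define a combinatorial statement $\Cov_k(\lambda,\theta)$ about $k$-uniform hypergraphs on $\lambda$ (\ref{d:cov}).

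\begin{mainthm}[ZFC]
If $T$ is simple and unstable and $(\theta,\lambda)$ is nice, then
\[ \SP_T(\lambda,\theta)\iff\Cov_{d(T)}(\lambda,\theta). \]
Every complete countable theory with infinite models is $\le_{\SP}$-equivalent to a member of the chain
\[ T_{=}\ \le_{\SP}\ \trg\ \le_{\SP}\ \cdots\ \le_{\SP}\ T_{5,4}\ \le_{\SP}\ T_{4,3}\ \le_{\SP}\ T_{3,2}, \]
where $T_=$ is the theory of an infinite set. In particular, $\le_{\SP}$ is linear.
\end{mainthm}

By Facts A and B, no two members of this chain can be proved equivalent.

Informally, to build a saturated model we must sort the small types into $\lambda$ consistent groups. The overlaps among the domains in one group form a simplicial complex. The principle $\Cov_k$ lets us arrange that this complex has no minimal non-face of size $\ge k$, and we prove that a theory of degree $k$ amalgamates over every such complex. The same amalgamation theorem lets us spread a single failure in dimension $k$ over an arbitrary hypergraph, which gives the converse.

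\setcounter{tocdepth}{1}
\tableofcontents

\section{Systems and complexes}\label{s:systems}

We first set up independent systems indexed by a simplicial complex. Such systems go back to \cite[Chapter XII]{Shc}; for versions in simple theories see \cite{Ko,ShU}.

\begin{conv}
Until \S\ref{s:order}, $T$ is a complete countable simple theory, and a \emph{model} is a small elementary submodel of the monster model. We use the standard properties of nonforking \cite{Kim,KP}: symmetry, transitivity, monotonicity, extension, finite and local character, existence of Morley sequences, and the independence theorem over models.

Tuples are countable. They may be empty or have repetitions. We index them by subsets of $\omega$, reindexing after concatenation, so there are at most $2^{\aleph_0}$ types of tuples over a countable set.
\end{conv}

\begin{defn}
A \emph{construction} is a sequence of tuples $\langle a_i:i<\delta\rangle$ with \emph{bases} $C_i\subseteq i$ such that $a_i\ind_{a_{C_i}}\{a_j:j<i\}$. Here $a_X=\bigcup_{i\in X}a_i$. A set $X\subseteq\delta$ is \emph{closed} if $C_i\subseteq X$ for all $i\in X$.
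\end{defn}

\begin{lemma}\label{l:closed}
If $X,Y$ are closed, then $a_X\ind_{a_{X\cap Y}}a_Y$.
\end{lemma}

\begin{proof}
Put $X_i=X\cap i$, $Y_i=Y\cap i$ and $Z_i=X_i\cap Y_i$. We show $a_{X_i}\ind_{a_{Z_i}}a_{Y_i}$ by induction on $i$. At a limit $i$, a formula which forks over $a_{Z_i}$ also forks over each earlier $a_{Z_j}$, so finite character applies. At a successor $i+1$ there is nothing to do unless $i\in X\cup Y$, say $i\in X$. Then $C_i\subseteq X_i$, so $a_i\ind_{a_{X_i}}a_{Y_i}$. By transitivity $a_{X_{i+1}}\ind_{a_{Z_i}}a_{Y_i}$. If also $i\in Y$, move $a_i$ into the base.
\end{proof}

\begin{defn}
Let $\Delta(V)$ be the set of finite subsets of $V$. A \emph{complex} on $V$ is a nonempty $K\subseteq\Delta(V)$ closed under subsets. Its members are \emph{faces}, and its \emph{vertices} are the elements of $\bigcup K$.
\begin{enumerate}
\item For finite $V\neq\emptyset$, $\partial V$ is the complex of proper subsets of $V$.
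\item The \emph{link} of a vertex $v$ is $\{s:v\notin s,\ s\cup\{v\}\in K\}$.
\item $K$ is \emph{flag} if its minimal non-faces have size at most $2$.
\item If $W$ is finite and $\pi$ is a partial map from $W$ to $V$, the \emph{pullback} $\pi^*K$ is $\{s\subseteq W:\pi[s]\in K\}$.
\item For a new point $x$, let $x*K=K\cup\{s\cup\{x\}:s\in K\}$.
\end{enumerate}
For finite $K$, both $x*K$ and the induced subcomplexes of $K$ are pullbacks of $K$.
\end{defn}

\begin{defn}
Given tuples $a=\langle a_s:s\in K\rangle$, write $a_{\le s}=\langle a_t:t\subseteq s\rangle$ and $a_{<s}=\langle a_t:t\subsetneq s\rangle$. The family is \emph{independent} if
\[ a_s\ind_{a_{<s}}\{a_t:t\in K,\ t\not\supseteq s\}\qquad\text{for all } s\in K. \]
It is a \emph{system on $K$} if, in addition, each $a_{\le s}$ enumerates a model. A \emph{system on $V$} means a system on $\Delta(V)$. If $f$ is a system on $W$ and $\sigma:V\to W$ is injective, then $f^\sigma=\langle f_{\sigma[s]}:s\in\Delta(V)\rangle$ is a system on $V$.
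\end{defn}

\begin{obs}\label{o:basic}\
\begin{enumerate}
\item[(a)] Fix a well-ordering of $K$ extending inclusion. A family on $K$ is independent iff it is a construction in this order, the base of $s$ being $\{t:t\subsetneq s\}$.
\item[(b)] Suppose the terms of a construction are grouped into tuples $a_s$, $s\in K$, so that the terms in each $a_{\le s}$ form a closed set. Then $\langle a_s\rangle$ is independent.
\item[(c)] Suppose $a$ is an independent family on $\Delta(V)$ whose restriction to $K$ is a system. Then there are tuples $e_s$, empty for $s\in K$, such that $\langle a_se_s\rangle$ is a system on $V$. They continue any construction of $a$, with $e_s$ having base $a_{\le s}e_{<s}$. In particular, every system on $K$ extends to one on $V$.
\end{enumerate}
\end{obs}

\begin{proof}
For (a) and (b), apply \ref{l:closed} to $\{t:t\subseteq s\}$ and $\{t:t\not\supseteq s\}$. For (c), go through the $s\notin K$ in order of size. Let $e_s$ enumerate a countable model containing $a_{\le s}e_{<s}$, independent over that set from $a$ and all earlier $e_t$. Then apply (b). For the last sentence, start with $a_s$ empty for $s\notin K$.
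\end{proof}

\begin{defn}\label{d:good}\
\begin{enumerate}
\item A \emph{diagram} on $K$ is a family of complete types $p_s(y_{\le s})$, $s\in K$, where $p_s$ is the type of a system on $s$, and $p_t\subseteq p_s$ for $t\subseteq s$. Call $K$ \emph{solvable} if every diagram on $K$ is realized by a system on $K$.
\item Systems $a,c$ \emph{agree on $K$} if $\tp(a_{\le s})=\tp(c_{\le s})$ for all $s\in K$.
\item Let $V$ be finite and $K$ a complex on $V$. A \emph{$K$-problem} is a diagram $\rho$ on $x*K$. A system on $V$ \emph{solves} $\rho$ if it extends to a system on $V\cup\{x\}$ realizing $\rho$.
\item $K$ is \emph{good} if each $K$-problem $\rho$ is solved by every system on $V$ which realizes $\rho{\restriction}K$. Equivalently, $\Delta(V)\cup(x*K)$ is solvable.
\end{enumerate}
\end{defn}

Thus the boundary of a $k$-element set is good iff the boundary of a $(k+1)$-element set is solvable.

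\begin{claim}\label{c:solv}\
\begin{enumerate}
\item[(a)] $\partial V$ is solvable if $|V|$ is $2$ or $3$.
\item[(b)] Pullbacks of solvable complexes are solvable, and pullbacks of good complexes are good. In particular, $\Delta(V)\cup\Delta(V')$ is solvable for finite $V,V'$.
\item[(c)] Whether $K$ is good does not depend on the ambient set $V$.
\item[(d)] A complex is solvable if all its finite induced subcomplexes are.
\end{enumerate}
\end{claim}

\begin{proof}
(a) For $|V|=2$ use extension. For $V=\{0,1,2\}$, the independence theorem over $a_\emptyset$ gives independent $a_{\{0\}},a_{\{1\}},a_{\{2\}}$ with the required types in pairs. Add the three $a_{\{i,j\}}$ by extension and use \ref{o:basic}(a).

(b) Given a diagram on $\pi^*K$, group its variables as $z_u=\langle y_s:\pi[s]=u\rangle$ for $u\in K$. Then $z_{\le u}=y_{\le S}$, where $S$ is the largest set with $\pi[S]\subseteq u$. By \ref{o:basic}(b) we have a diagram on $K$. Realize it, and list the resulting $a_s$ group by group, respecting inclusion. Suppose $\pi[s]=u$. The type $p_S$ says that $a_s$ is independent over $a_{<s}$ from the earlier terms inside $z_{\le u}$. Over those terms, $a_s$ is independent from all earlier groups. By transitivity and \ref{o:basic}(a), $\langle a_s\rangle$ is a system.

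For goodness, extend $\pi$ by $x\mapsto x$. A union of two simplices is a pullback of $\partial\{0,1\}$.

(c) To pass from $V$ to $V'\supseteq V$, solve the problem over $V$ and then amalgamate $\Delta(V\cup\{x\})$ with $\Delta(V')$. The other direction is a case of (b).

(d) Given that $a_{\le s}$ realizes $p_s$, the condition $b\ind_{a_{<s}}a_s$ says that $b$ satisfies no formula $\varphi(z,a_{\le s})$ forking over $a_{<s}$. The set of such $\varphi$ depends only on $p_s$. So being a system which realizes the diagram is type-definable, and compactness applies.
\end{proof}

\begin{claim}\label{c:tools}\
\begin{enumerate}
\item[(a)] \emph{(Attaching.)} Let $J$ be a complex with finite vertex set $W$, let $V\subseteq W$, and suppose each vertex in $W\setminus V$ has a good link. Given a diagram on $J$, any system on $V$ which realizes it on $J\cap\Delta(V)$ extends to a system on $W$ which realizes it.
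\item[(b)] If all links in a finite complex $K$ are good, then $K$ is solvable, and every $K$-problem is solved by some system.
\item[(c)] \emph{(Transfer.)} Let $K\subseteq K'$ be complexes on $V$, with $K'$ good. Systems on $V$ which agree on $K'$ solve the same $K$-problems.
\end{enumerate}
\end{claim}

\begin{proof}
(a) Add the vertices one at a time. The part of the link lying on the vertices already present is good by \ref{c:solv}(b).

(b) Apply (a) with $V=\emptyset$. The pullback $x*K$ is then solvable too.

(c) Suppose $a$ solves $\rho$ by means of $\hat a$. The types of $\hat a$ on $x*K'$ form a $K'$-problem extending $\rho$. Any system agreeing with $a$ on $K'$ solves this problem.
\end{proof}

\begin{defn}\label{d:degree}
The \emph{degree} $d(T)$ is the least $k\ge2$ such that the boundary of a $k$-element set is not good, and is $\infty$ if there is none. By \ref{c:solv}(a), $d(T)\ge3$.
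\end{defn}

\begin{expl}\label{e:degree}
We have $d(\trg)=\infty$ and $d(T_{k+1,k})=k$ for $k\ge3$. These theories eliminate quantifiers, and $A\ind_CB$ means $A\cap B\subseteq C$ \cite{Hr}. So each element of a system has a \emph{support}, the least $s$ such that it lies in $a_{\le s}$.

Given a diagram on $\partial V$, glue the structures it describes, with no further edges or identifications. For $\trg$ this always gives a realization. For $T_{k+1,k}$ it does so when $|V|\le k$. Indeed, a forbidden clique cannot lie in one face, so it has at most $k$ elements whose supports together cover $V$. These lie in an edge, but every edge lies in a face.

For $|V|=k+1$, build a diagram by induction on $s\in\partial V$, gluing the smaller faces and extending the result to a countable model. Choose an element $z_v$ of support $\{v\}$ for each $v$, and when $|s|=k$ add the edge $\{z_v:v\in s\}$ before extending. A clique through this edge would need one more element $z$, necessarily of empty support. But no edge joins such a $z$ to $k-1$ of the $z_v$. So we obtain a diagram, and any realization of it would contain the forbidden clique $\{z_v:v\in V\}$.
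\end{expl}

\section{Amalgamation over complexes}\label{s:amalg}

In this section we show that goodness of a complex can be ensured by bounding the size of its minimal non-faces. We begin with flag complexes. The plan is to place a given system next to one which solves the problem, and to move from the first to the second one vertex at a time. The next lemma does the placing.

\begin{lemma}\label{l:sum}
Let $a,c$ be systems on a finite set $V$ which agree on $K$. There are systems $a^*,c^*$ on $V\times\{0,2\}$ such that:
\begin{enumerate}
\item on $V\times\{0\}$ they are copies of $a$ and of $c$, respectively;
\item on $V\times\{2\}$ both are copies of $c$;
\item they agree on all sets $(s\times\{0\})\cup(t\times\{2\})$ with $s\in K$ and $t\subseteq V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a nonprincipal ultrafilter on $\omega$. For $s\subseteq V$ let $N_s,N'_s$ be the ultrapowers of the models $a_{\le s},c_{\le s}$. They are $\aleph_1$-saturated. For $s\in K$, the map $a_{\le s}\mapsto c_{\le s}$ induces an isomorphism $h_s:N_s\to N'_s$, and $h_t\subseteq h_s$ for $t\subseteq s$. We shall use:
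\begin{quote}
$(*)$ Let $s\in K$, let $B\subseteq N_s$, $E\subseteq N_V$, $E'\subseteq N'_V$ be countable, and let $r$ be a complete type over $B$. Then $r$ has a realization $e$ in $N_s$ with $e\ind_BE$ and $h_s(e)\ind_{h_s(B)}E'$.
\end{quote}
To see this, choose a countable $D$ with $B\subseteq D\subseteq N_s$, $E\ind_DN_s$ and $E'\ind_{h_s(D)}N'_s$. Realize in $N_s$ a nonforking extension of $r$ to $D$, and use transitivity.

Put $a$ and $c$ on $V\times\{0\}$. Apply $(*)$ with $s=\emptyset$, $B=a_\emptyset$, $E=a$, $E'=c$ to find in $N_\emptyset$ a copy of $c$ with base $a_\emptyset$. Put this copy on $V\times\{2\}$ in $a^*$, and its image under $h_\emptyset$ in $c^*$.

Next go through the sets $u=(s\times\{0\})\cup(t\times\{2\})$ with $s\in K$ and $s,t\ne\emptyset$, in order of size. Inductively $a^*_{<u}\subseteq N_s$ and $h_s(a^*_{<u})=c^*_{<u}$. By $(*)$ choose $a^*_u$ in $N_s$ enumerating a model which contains $a^*_{<u}$, so that both it and $c^*_u=h_s(a^*_u)$ are independent over their bases from all previous choices. Finally complete both families by \ref{o:basic}(c). The maps $h_s$ witness (3).
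\end{proof}

\begin{lemma}\label{l:flag}
Every finite flag complex $K$ is good.
\end{lemma}

\begin{proof}
We use induction on the number of vertices, and then on the number of non-adjacent pairs. Let $V=\{v_1,\dots,v_n\}$ be the vertex set; the case $n=0$ is trivial. Links are flag, hence good by induction. If some vertex is adjacent to all others, $K$ is a pullback of its link. So assume that every vertex has a non-neighbor.

Let $\rho$ be a $K$-problem and let $a$ realize $\rho{\restriction}K$. By \ref{c:tools}(b) some $c$ solves $\rho$. Let $a^*,c^*$ be given by \ref{l:sum}.

\smallskip\noindent\emph{Step 1: a path from $c$ to $c$.}
For $j\le n$, let $\sigma_j(v_i)$ be $(v_i,1)$ if $i\le j$ and $(v_i,0)$ otherwise. There is a system $e$ on $V\times\{0,1\}$ such that each $e^{\sigma_j}$ has the type of $c$. Indeed, start with $c$ on $V\times\{0\}$, and at stage $j$ amalgamate the system built so far with a copy of $c$ on $\sigma_j[V]$. These two simplices meet in $\sigma_{j-1}[V\setminus\{v_j\}]$, where the types agree.

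By \ref{c:solv}, the pullback of $\partial\{0,1,2\}$ to $V\times\{0,1,2\}$ is solvable. So there is a system $g$ on $V\times\{0,1,2\}$ which is a copy of $c^*$ on layers $0,2$, a copy of $e$ on layers $0,1$, and a copy of $e$ on layers $2,1$. Let $\pi$ be the projection to $V$. Running through the first copy of $e$ forwards and the second backwards, we get sections $\sigma_0,\dots,\sigma_{2n}$ of $\pi$. The first lies in layer $0$ and the last in layer $2$. Consecutive sections differ at one vertex, and every $g^{\sigma_j}$ has the type of $c$.

\smallskip\noindent\emph{Step 2: a path from $a$ to $c$.}
Links in $\pi^*K$ are pullbacks of links in $K$, so they are good. By \ref{l:sum}(3) and Attaching, $a^*$ extends to a system $f$ on $V\times\{0,1,2\}$ which agrees with $g$ on $\pi^*K$. Now $f^{\sigma_0}$ is a copy of $a$ and $f^{\sigma_{2n}}$ is a copy of $c$. It remains to show, for consecutive sections $\sigma,\tau$, that $f^\sigma$ solves $\rho$ iff $f^\tau$ does.

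\smallskip\noindent\emph{Step 3: one move.}
Say $\sigma,\tau$ differ at $v$, and let $w$ be a non-neighbor of $v$. Let $K_1$ be the flag complex obtained by making $v,w$ adjacent, and let $K_2=\{s\subseteq V:\{v,w\}\not\subseteq s\}$. Both contain $K$. The first is good by induction, and the second as a pullback of $\partial\{v,w\}$.

Let $W=\sigma[V]\cup\tau[V]$, let $J$ be the pullback of $K_1$ to $W$, and let $w'=\sigma(w)=\tau(w)$. Faces of $J$ omitting $w'$ belong to $\pi^*K$, so $f$ and $g$ agree on them. The link of $w'$ in $J$ is a pullback of the link of $w$ in $K_1$, which is flag with fewer than $n$ vertices. By Attaching, $g{\restriction}(W\setminus\{w'\})$ extends to a system $h$ on $W$ which agrees with $f$ on $J$.

Then $f^\sigma,h^\sigma$ agree on $K_1$, and so do $h^\tau,f^\tau$. Moreover $h^\sigma,h^\tau$ agree on $K_2$: they coincide on $V\setminus\{v\}$, and on $V\setminus\{w\}$ both have the type of $c{\restriction}(V\setminus\{w\})$. Three applications of Transfer finish the proof.
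\end{proof}

To allow larger non-faces we need relations which cannot be described in lower arity.

\begin{claim}\label{c:ramsey}
For each $j\ge1$ there are sets $I_1,\dots,I_j$ and $P\subseteq I=I_1\times\dots\times I_j$ with the following property. Whenever $\chi_1,\dots,\chi_j:I\to2^{\aleph_0}$ and each $\chi_\ell$ does not depend on coordinate $\ell$, there are $\eta\in P$ and $\nu\in I\setminus P$ with $\chi_\ell(\eta)=\chi_\ell(\nu)$ for all $\ell$.
\end{claim}

\begin{proof}
For $j=1$ take $I_1=\{0,1\}$ and $P=\{0\}$. Suppose $P'$ works for $j$, on sets of size at most $\mu$. By the Erd\H{o}s--Rado theorem there is $\kappa$ such that every coloring of $\kappa^j$ with $2^{\aleph_0}$ colors is constant on a box with sides of size $\mu$. Let $I_1=\dots=I_j=\kappa$, let $I_{j+1}$ be the power set of $\kappa^j$, and let $P$ be membership. Given the colorings, $\chi_{j+1}$ is constant on such a box. Fix the last coordinate to be a copy of $P'$ inside the box, and apply the property of $P'$.
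\end{proof}

\begin{theorem}\label{t:amalg}
A finite complex is good if all its minimal non-faces have size less than $d(T)$.
\end{theorem}

\begin{proof}
Let $\mathcal K_n$ consist of those complexes as in the statement whose vertices can be partitioned into $n$ parts, no face meeting a part twice. Links of members of $\mathcal K_n$ lie in $\mathcal K_{n-1}$. We show that each $K\in\mathcal K_n$ is good, by induction on $n$, and then on the number of partial transversals of the partition which are not faces. By \ref{c:tools}(b) and induction, all members of $\mathcal K_n$ are solvable.

Let $V$ be the vertex set of $K$. If every partial transversal is a face, then $K$ is flag and \ref{l:flag} applies. Otherwise some partial transversal $m$ is a minimal non-face. Let $K_1$ have as minimal non-faces those of $K$ other than $m$, and let $K_2=\{s\subseteq V:m\not\subseteq s\}$. Then $K=K_1\cap K_2$. The complex $K_1$ is good by induction. The complex $K_2$ is good because it is a pullback of $\partial m$ and $2\le|m|<d(T)$.

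Let $\rho$ be a $K$-problem, let $a$ realize $\rho{\restriction}K$, and let $c$ solve $\rho$. Take $P\subseteq\prod_{v\in m}I_v$ from \ref{c:ramsey}. Form $W$ from $V$ by replacing each $v\in m$ with $\{v\}\times I_v$, and let $\pi:W\to V$ be the projection. Put
\[ J=\{s\subseteq W:\pi\text{ is injective on }s\text{ and }\pi[s]\in K_1\}. \]
Finite induced subcomplexes of $J$ lie in $\mathcal K_n$, so $J$ is solvable by \ref{c:solv}(d).

Define a diagram on $J$ as follows. If $m\not\subseteq\pi[s]$, then $\pi[s]\in K$, and we give $s$ the common type of $a$ and $c$ on $\pi[s]$. Otherwise $s$ determines a point of $\prod_vI_v$. Use the type from $a$ if this point is in $P$, and the type from $c$ if not. Let $f$ be a system on $W$ realizing this diagram.

Regard each $\eta\in\prod_vI_v$ as a section of $\pi$. For $v\in m$, the type of $f^\eta{\restriction}(V\setminus\{v\})$ does not depend on $\eta(v)$. So there are $\eta\in P$ and $\nu\notin P$ such that $f^\eta,f^\nu$ agree on $K_2$. Also $a,f^\eta$ agree on $K_1$, and so do $f^\nu,c$. By Transfer, $a$ solves $\rho$.
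\end{proof}

\section{A covering principle}\label{s:cov}

We now isolate the set-theoretic side of the problem.

\begin{defn}\label{d:cov}
Let $(\theta,\lambda)$ be nice.
\begin{enumerate}
\item $\Sep(\lambda,\theta)$ says that there are $\lambda$ functions $\lambda\to2$ such that every partial function from $\lambda$ to $2$ of size $<\theta$ extends to one of them.
\item Let $H\subseteq[\lambda]^k$. Call $U\subseteq\lambda$ \emph{$H$-independent} if $[U]^k\cap H=\emptyset$. Call $Y\subseteq[\lambda]^{k-1}$ \emph{$H$-free} if no $w\in H$ has $[w]^{k-1}\subseteq Y$.
\item For $3\le k<\omega$, $\Cov_k(\lambda,\theta)$ is the conjunction of $\Sep(\lambda,\theta)$ with the following statement. For every $H\subseteq[\lambda]^k$ there is a family of at most $\lambda$ many $H$-free sets such that, for each $H$-independent $U$ of size $<\theta$, some member of the family contains $[U]^{k-1}$.
\item $\Cov_\infty(\lambda,\theta)$ is $\Sep(\lambda,\theta)$.
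\end{enumerate}
\end{defn}

The statement $\Sep$ is of the kind proved by Engelking and Kar\l{}owicz \cite{EK}. Its role in this problem comes from \cite{Sh93,ShU}.

\begin{conv}
If $\lambda^{<\theta}=\lambda$, then $\SP_T(\lambda,\theta)$ and all the $\Cov_k(\lambda,\theta)$ hold. So until \S\ref{s:order} we fix a nice pair with $\theta>\aleph_1$, and omit it from the notation.
\end{conv}

\begin{obs}\label{o:sep}
Assume $\Sep$. Let $|I|\le\lambda$ and let $X_i$, $i\in I$, be nonempty sets of size at most $2^{\aleph_0}$. There are at most $\lambda$ elements of $\prod_iX_i$ such that every partial choice function of size $<\theta$ extends to one of them.
\end{obs}

\begin{proof}
Code the members of each $X_i$ by subsets of $\omega$, and apply $\Sep$ on $I\times\omega$.
\end{proof}

The principle $\Cov_k$ mentions only constraints of size $k$, but it also handles constraints of all larger sizes at once. Call $U$ a \emph{clique} of a complex $\Sigma$ if $\Delta(U)\subseteq\Sigma$.

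\begin{lemma}\label{l:refine}
Assume $\Cov_k$, where $3\le k\le\infty$, and let $\Sigma$ be a complex on $\lambda$. There are at most $\lambda$ subcomplexes of $\Sigma$, each with all minimal non-faces of size $<k$, such that every clique of $\Sigma$ of size $<\theta$ is a clique of one of them.
\end{lemma}

\begin{proof}
For $k=\infty$ take $\Sigma$ itself. Otherwise let $H$ be the hypergraph on the nonempty finite subsets of $\lambda$ whose edges are the $k$-sets with union not in $\Sigma$. For each $Y$ in a covering family for $H$, put
\[ \Sigma_Y=\{t\in\Sigma:\text{every $(k-1)$-set of nonempty subsets of $t$ lies in }Y\}. \]
If $U$ is a clique of $\Sigma$ of size $<\theta$, then $\Delta(U)\setminus\{\emptyset\}$ is $H$-independent, so $U$ is a clique of some $\Sigma_Y$. Moreover:
\begin{quote}
$(**)$ If $w$ is finite, $|w|\ge k$ and $\partial w\subseteq\Sigma_Y$, then $w\in\Sigma$.
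\end{quote}
To see this, partition $w$ into $k$ nonempty pieces. Any $k-1$ of them lie in a proper subset of $w$, and so form a member of $Y$. As $Y$ is $H$-free, the $k$ pieces do not form an edge.

Repeat this with each $\Sigma_Y$ in place of $\Sigma$, and so on. We get at most $\lambda^{\aleph_0}=\lambda$ sequences $\Sigma=\Sigma_0\supseteq\Sigma_1\supseteq\cdots$. Each $U$ as above is a clique of $\bigcap_n\Sigma_n$ for one of them. By $(**)$, these intersections have no minimal non-face of size $\ge k$.
\end{proof}

\begin{claim}\label{c:mono}
If $3\le k\le j\le\infty$, then $\Cov_k$ implies $\Cov_j$.
\end{claim}

\begin{proof}
We may assume $j$ is finite. Given $H\subseteq[\lambda]^j$, apply \ref{l:refine} to the complex of finite $H$-independent sets. For each resulting $\Sigma'$, the set $\Sigma'\cap[\lambda]^{j-1}$ is $H$-free, since otherwise some edge of $H$ would be a minimal non-face of $\Sigma'$.
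\end{proof}

\section{Saturation via covering}\label{s:upper}

As in \cite{Sh93,ShU}, we group small types according to a countable base. We record with each type a whole system of models, use $\Sep$ to make these systems match on overlaps, and use \ref{l:refine} to control the shape of the overlaps.

\begin{theorem}\label{t:upper}
$\Cov_{d(T)}$ implies $\SP_T$.
\end{theorem}

\begin{proof}
Let $M=\{m_\alpha:\alpha<\lambda\}$ be a model. We find at most $\lambda$ consistent partial types such that every $1$-type over a subset of $M$ of size $<\theta$ is contained in one of them. This suffices: realize them in a model of size $\lambda$, and iterate $\theta$ times.

\smallskip\noindent\emph{Step 1: coordinates.}
By local character, $\langle m_\alpha\rangle$ is a construction with countable bases. Write $\cl(s)$ for the least closed subset of $\lambda$ containing $s$; it is countable for finite $s$. Continue the construction by tuples $e_s$, $s\in\Delta(\lambda)$, in order of size. Here $e_s$ has base $m_{\cl(s)}e_{<s}$ and enumerates a countable model containing that base.

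For closed $U\subseteq\lambda$, let $A_U$ consist of the terms $m_\alpha$ for $\alpha\in U$ and $e_s$ for $s\subseteq U$. This is a closed set of terms. It is a model, being the directed union of those $e_s$. As sets of terms, $A_U\cap A_{U'}=A_{U\cap U'}$.

\smallskip\noindent\emph{Step 2: the partial types.}
Fix a countable closed $R\subseteq\lambda$, and write $A(s)=A_{R\cup\cl(s)}$. For $U\subseteq\lambda$, call a family of $\omega$-tuples $\langle b_s:s\in\Delta(U)\rangle$ \emph{admissible} if each $b_s$ enumerates a model containing $A(s)b_{<s}$ and
\[ b_s\ind_{A(s)b_{<s}}A_\lambda\cup\{b_t:t\not\supseteq s\}. \]
By \ref{l:closed}, this independence holds whenever the $b_s$ continue our construction with bases $A(s)b_{<s}$.

Consider functions $q$ assigning to each $s\in\Delta(\lambda)$ a complete type over $A(s)$ in variables for $b_{\le s}$. By \ref{o:sep}, fix at most $\lambda$ of these which extend all such partial functions of size $<\theta$. For each of them let $\Sigma_{R,q}$ be the set of finite $s$ for which some admissible family on $\Delta(s)$ realizes $q(t)$ for all $t\subseteq s$. If nonempty, this is a complex, and we apply \ref{l:refine} to it with $k=d(T)$.

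For each resulting subcomplex $\Sigma'$, let $p_{R,q,\Sigma'}(z)$ be the set of formulas in
\[ \bigcup\{q(s):\cl(s)\text{ is a clique of }\Sigma'\} \]
whose only free variable is $z$, the variable for the first entry of $b_\emptyset$. As $\lambda^{\aleph_0}=\lambda$, there are at most $\lambda$ triples $(R,q,\Sigma')$.

\smallskip\noindent\emph{Step 3: every small type is covered.}
Let $p$ be a $1$-type over $m_U$, where $U$ is closed and $|U|<\theta$. Realize it by $c$, and choose a countable closed $R$ with $c\ind_{A_R}A_\lambda$. Let $b_\emptyset$ enumerate a countable model containing $cA_R$, with first entry $c$, so that $b_\emptyset\ind_{cA_R}A_\lambda$. Then $b_\emptyset\ind_{A_R}A_\lambda$, and by extension we can continue to an admissible family on $\Delta(U)$.

Some chosen $q$ extends $s\mapsto\tp(b_{\le s}/A(s))$. Then $U$ is a clique of $\Sigma_{R,q}$, hence of some $\Sigma'$. So $p\subseteq p_{R,q,\Sigma'}$.

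\smallskip\noindent\emph{Step 4: consistency.}
Fix $(R,q,\Sigma')$ and finite $s_1,\dots,s_n$ whose closures are cliques of $\Sigma'$. Let $V$ be the finite partition of $\bigcup_i\cl(s_i)$ generated by the sets $\cl(s_i)$, and put
\[ K=\{S\subseteq V:\textstyle\bigcup S\text{ is a clique of }\Sigma'\}. \]
If $S\notin K$, then $\bigcup S$ contains a non-face of $\Sigma'$ of size $<d(T)$, which meets fewer than $d(T)$ members of $S$. So $K$ is good by Theorem \ref{t:amalg}.

For $S\subseteq V$ let $U_S$ be the largest closed subset of $\bigcup S$. Then $U_S\cap U_{S'}=U_{S\cap S'}$. So each term of $A_{R\cup U_V}$ belongs to $A_{R\cup U_S}$ for a least $S$; put it into the tuple $a_S$. By \ref{o:basic}(b), $a$ is a system on $V$, with $a_{\le S}=A_{R\cup U_S}$.

For $S\in K$, all finite subsets of $U_S$ lie in $\Sigma_{R,q}$. Hence $q_S=\bigcup\{q(t):t\in\Delta(U_S)\}$ is a directed union, and is a complete type over $a_{\le S}$. Let $\langle b_t\rangle$ realize it. By admissibility and finite character, the $b_t$ continue the construction of $a_{\le S}$ with bases $A(t)b_{<t}$. Put $b_t$ into the tuple with index $S'\cup\{x\}$, where $S'$ is least with $t\subseteq U_{S'}$. The terms with index contained in $S'\cup\{x\}$ form a closed set, and they enumerate the model $\bigcup_{t\subseteq U_{S'}}b_t$. By \ref{o:basic}(b) we have a system on $S\cup\{x\}$.

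Since $q_{S'}\subseteq q_S$ for $S'\subseteq S$, the types of these systems form a $K$-problem. As $K$ is good, $a$ solves it, so $\bigcup_{S\in K}q_S$ is consistent. Each $\cl(s_i)$ is $U_S$ for some $S\in K$. Hence $q(s_1)\cup\dots\cup q(s_n)$ is consistent.
\end{proof}

\section{Covering via saturation}\label{s:lower}

For the converse we first show that a saturated model supplies enough nonforking types. For the random graph this is in \cite{ShU}.

\begin{claim}\label{c:types}
Assume $\SP_T$. Let $M\subseteq A$, where $M$ is a countable model and $|A|\le\lambda$. There are at most $\lambda$ complete types over $A$, not forking over $M$, such that the following holds. Whenever $M\subseteq B\subseteq A$, $|B|<\theta$ and $e\ind_MB$, the type $\tp(e/B)$ extends to one of them.
\end{claim}

\begin{proof}
Let $\langle A_i:i<\omega_1\rangle$ be a Morley sequence in $\tp(A/M)$. Let $N$ be a $\theta$-saturated model of size $\lambda$ containing it. Take the copies over $A$ of all types $\tp(e'/A_i)$, where $e'$ is a tuple from $N$ and $e'\ind_MA_i$. There are at most $\lambda^{\aleph_0}=\lambda$ of them.

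Let $r(y,B)=\tp(e/B)$, and let $B_i$ be the copy of $B$ in $A_i$. As $r$ does not divide over $M$, the set $\bigcup_ir(y,B_i)$ is consistent. It has size $<\theta$, so some $e'$ in $N$ realizes it. By local character there is $i<\omega_1$ with $e'\ind_{MA_{<i}}A_i$. Since $A_i\ind_MA_{<i}$, we get $e'\ind_MA_i$, as required.
\end{proof}

\begin{theorem}\label{t:lower}
If $T$ is unstable, then $\SP_T$ implies $\Cov_{d(T)}$.
\end{theorem}

\begin{proof}
Being simple and unstable, $T$ has a formula with the independence property \cite{Sh93}. Take a $\theta$-saturated model of size $\lambda$ containing a shattered set of size $\lambda$. The traces on this set of the finite tuples of the model witness $\Sep$. So assume $k=d(T)$ is finite, and fix $H\subseteq[\lambda]^k$.

Let $m=\{0,\dots,k-1\}$. There are a $\partial m$-problem $\rho$ and a system $a$ on $m$ which realizes $\rho{\restriction}\partial m$ but does not solve $\rho$. By minimality of $k$, the links in $\partial m$ are good. So some system $c$ solves $\rho$, by means of a system $\hat c$ on $m\cup\{x\}$.

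\smallskip\noindent\emph{Step 1: coding $H$.}
Let $V=m\times\lambda$, and let $Q$ be the flag complex of subsets of $V$ on which the projection to $m$ is injective. Define a diagram on $Q$ as follows. A face of size $<k$ gets the common type of $a$ and $c$ on its projection. A face $\{(i,\alpha_i):i<k\}$ gets the type of $a$ if $\{\alpha_i:i<k\}\in H$, and that of $c$ otherwise. By \ref{l:flag}, \ref{c:tools}(b) and \ref{c:solv}(d), some system $f$ on $V$ realizes this diagram. Let $F$ be the set of nonempty faces of $Q$ of size $<k$.

Let $U$ be $H$-independent with $|U|<\theta$. Write $V_U=m\times U$ and $f_U=f{\restriction}V_U$. Every $k$-element face of $Q$ inside $V_U$ carries the type of $c$. By \ref{l:flag} and \ref{c:solv}(d), $f_U$ extends to a system on $V_U\cup\{x\}$ which copies $\hat c$ on $t\cup\{x\}$ for each $t\in Q$ inside $V_U$. Call its tuple at $\{x\}$ by the name $e^U$, and its tuple at $t\cup\{x\}$ by the name $y^U_t$, for $t\in F$ inside $V_U$.

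\smallskip\noindent\emph{Step 2: sorting the sets $U$ into $\lambda$ classes.}
Apply \ref{c:types} to $f_\emptyset\subseteq f$, and assign to each $U$ one of the resulting types $r\supseteq\tp(e^U/f_U)$. For each $r$ which occurs, fix a realization $e$. By \ref{o:basic}(c), also fix a system $g$ on $V\cup\{x\}$ extending $f$ with $g_{\{x\}}=e$.

Let $U$ be assigned to $r$. By an automorphism over $f_U$ and extension, we may assume that $e^U=e$ and $\langle y^U_t\rangle\ind_{f_Ue}g$. Then the $y^U_t$ continue the construction $g$, with bases
\[ C_t=f_{\le t}\cup e\cup\{y^U_s:\emptyset\ne s\subsetneq t\}. \]
Take a disjoint copy $V'=\{v':v\in V\}$, and put $t^+=t\cup t'\cup\{x\}$ for $t\subseteq V$. Define a family on $\Delta(V_U^+)$ by using $g$ on subsets of $V_U\cup\{x\}$, putting $y^U_t$ at $t^+$, and putting the empty tuple elsewhere. It is independent by \ref{o:basic}(b). Enlarge it by \ref{o:basic}(c) to a system $h^U$, without changing $g$, and keeping $y^U_t$ in a fixed set of coordinates of $h^U_{t^+}$.

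In the resulting construction, the terms of $C_ty^U_t$ and the terms of $h^U_{<t^+}$ are closed sets with intersection $C_t$. By \ref{l:closed},
\begin{equation}\label{eq:ind}
y^U_t\ind_{C_t}h^U_{<t^+}.
\end{equation}
The map $t\mapsto\tp(h^U_{\le t^+})$ is a partial function on $F$ of size $<\theta$. Assign to $U$ a total function $\chi$ extending it, from a family given by \ref{o:sep}. Call $(r,\chi)$ the \emph{class} of $U$. There are at most $\lambda$ classes. Put
\[ Y_{r,\chi}=\bigcup\{[U]^{k-1}:U\text{ has class }(r,\chi)\}. \]

\smallskip\noindent\emph{Step 3: each $Y_{r,\chi}$ is $H$-free.}
Suppose $\{\alpha_i:i<k\}\in H$ has all its $(k-1)$-subsets in $Y_{r,\chi}$. Let $w=\{(i,\alpha_i):i<k\}$, so that $f{\restriction}w$ is a copy of $a$. Each nonempty $t\subsetneq w$ lies in $V_U$ for some $U$ of class $(r,\chi)$. Therefore $\chi(t)$ is the type of a system on $t^+$. It extends the type of $g$ on $t\cup\{x\}$, and it extends $\chi(s)$ for all nonempty $s\subseteq t$. So these types define a diagram on
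\[ J=\{u:u\subseteq t^+\text{ for some }t\subsetneq w\}. \]
For $v\in w$, the link of $v'$ in $J$ is a pullback of $\partial(w\setminus\{v\})$, hence is good. By Attaching, $g{\restriction}(w\cup\{x\})$ extends to a system $h$ on $w^+$ realizing the diagram.

Let $y_t$ be the part of $h_{t^+}$ in the fixed coordinates. Extend $f{\restriction}w$ by putting $e$ at $\{x\}$ and $y_t$ at $t\cup\{x\}$, for nonempty $t\subsetneq w$. This family has the types required by $\rho$, since they are recorded in the $\chi(t)$.

To see that it is independent, list $f{\restriction}w$ first, then $e$, then the $y_t$ by size. We have $e\ind_{f_\emptyset}f$. Since $h$ is a system, $y_t$ is independent from the earlier terms over $h_{<t^+}$. The relation \eqref{eq:ind} is recorded in $\chi(t)$, so it holds for $y_t$ and $h$. By transitivity, $y_t$ is independent from the earlier terms over $f_{\le t}\,e\,y_{<t}$. By \ref{o:basic}, $f{\restriction}w$ solves $\rho$, contrary to the choice of $a$.
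\end{proof}

\section{The order}\label{s:order}

We now collect the results. Put $d(T)=2$ when $T$ is not simple.

\begin{proof}[Proof of the Main Theorem]
The equivalence is Theorems \ref{t:upper} and \ref{t:lower}. With Claim \ref{c:mono} and Fact A, it shows that for unstable $T_0,T_1$,
\[ d(T_0)\ge d(T_1)\ \Longrightarrow\ T_0\le_{\SP}T_1. \]
By Example \ref{e:degree}, an unstable theory of finite degree $k$ is equivalent to $T_{k+1,k}$, and one of infinite degree is equivalent to $\trg$. By Fact A, the stable theories form the least class.
\end{proof}

\begin{concl}
In ZFC, $\le_{\SP}$ is linear and has countably many classes, and the generic tetrahedron-free hypergraph $T_{4,3}$ is greatest among the simple theories. It is consistent that the order type is exactly $2+\omega^*$, and that for unstable theories $T_0\le_{\SP}T_1$ iff $d(T_0)\ge d(T_1)$.
\end{concl}

\begin{proof}
Only the last sentence remains. In the model of Fact B, the theories $T_{k+1,k}$ for $k\ge2$ form a strictly descending chain. So $\trg$, which lies below all of them, lies strictly below each. By Fact A it lies strictly above the stable theories.
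\end{proof}

\begin{disc}
The comparison with Keisler's order may be instructive. The incomparable theories of \cite{MS2} differ in the growth rates of sequences of finite graphs. Here the assumption $\lambda^{\aleph_0}=\lambda$ lets us fix any countable amount of information at no cost, as in \ref{l:refine} and in Step 2 of \ref{t:upper}. What remains of a simple unstable theory after this is just its degree.

The remaining questions about the shape of $\le_{\SP}$ are set-theoretic. Under GCH the principles $\Cov_k$ all coincide, and in the model of Fact B they are all different. Which other patterns of coincidence are consistent? Does the covering statement in \ref{d:cov}(3) already imply $\Sep$?
\end{disc}

\begin{thebibliography}{99}

\bibitem{EK} R. Engelking and M. Kar\l{}owicz, \emph{Some theorems of set theory and their topological consequences}, Fund. Math. 57 (1965), 275--285.

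\bibitem{Hr} E. Hrushovski, \emph{Pseudo-finite fields and related structures}, in: Model Theory and Applications, Quad. Mat. 11 (2002), 151--212.

\bibitem{Kim} B. Kim, \emph{Forking in simple unstable theories}, J. London Math. Soc. 57 (1998), 257--267.

\bibitem{KP} B. Kim and A. Pillay, \emph{Simple theories}, Ann. Pure Appl. Logic 88 (1997), 149--164.

\bibitem{Ko} A. Kolesnikov, \emph{$n$-Simple theories}, Ann. Pure Appl. Logic 131 (2005), 227--261.

\bibitem{MS1} M. Malliaris and S. Shelah, \emph{Keisler's order has infinitely many classes}, Israel J. Math. 224 (2018), 189--230.

\bibitem{MS2} M. Malliaris and S. Shelah, \emph{Keisler's order is not simple (and simple theories may not be either)}, Adv. Math. 392 (2021); arXiv:1906.10241.

\bibitem{Sh93} S. Shelah, \emph{Simple unstable theories}, Ann. Math. Logic 19 (1980), 177--203.

\bibitem{Shc} S. Shelah, \emph{Classification Theory and the Number of Non-Isomorphic Models}, second edition, North-Holland, 1990.

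\bibitem{Sh702} S. Shelah, \emph{On what I do not understand (and have something to say), model theory}, Math. Japonica 51 (2000), 329--377.

\bibitem{ShU} S. Shelah and D. Ulrich, \emph{$\le_{\SP}$ can have infinitely many classes}, arXiv:1804.08523.

\end{thebibliography}

\end{document}
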